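\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{introthm}{Theorem~\ref{thm:main}}
\newtheorem*{introcor}{Corollary~\ref{cor:fano}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\PP{{\mathbb P}}
\def\cJ{{\mathcal J}}
\def\cL{{\mathcal L}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\df}{def}

\begin{document}

\title[Fano varieties of given Picard index]
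{Boundedness of rationally connected\\ Fano varieties of given Picard index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the rationally connected Fano varieties of Picard number one with given dimension and given index of the Picard group in the divisor class group form a bounded family. The varieties are only assumed to be normal; their singularities may be worse than log canonical. This was known for log terminal varieties and for varieties with a torus action of complexity one. The Fano condition can be relaxed to an upper bound on the canonical class. As a consequence, the unirational standard graded factorial algebras of given dimension and $a$-invariant lie in finitely many families. Examples show that rational connectedness, Picard number one and the bound on the Picard index are all needed.
\end{abstract}

\maketitle

\section*{Introduction}

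We work over the complex numbers. By a Fano variety we mean a normal projective variety $X$ with ample anticanonical divisor; nothing more is assumed about the singularities. Our aim is to bound such varieties in terms of their dimension and their \emph{Picard index} $[\Cl(X):\Pic(X)]$.

Hausen, Herppich and S\"u{\ss}~\cite{HHS} did this for $\Cl(X)\cong\ZZ$ in the presence of a torus action of complexity one, and Herppich~\cite{He} allowed torsion in $\Cl(X)$. Their proofs rest on an explicit presentation of the Cox ring. Many of the varieties they find are not log canonical, and so lie outside the general theory. Indeed, boundedness for fixed Gorenstein index~\cite{HMX}, the Borisov--Alexeev--Borisov theorem~\cite{Bi1} and the results on rationally connected varieties with nef anticanonical class~\cite{BDS,HJ,Bi3} all need log terminal singularities. Without this assumption, there are unbounded series of cones, see~\cite{HW,Is}.

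We show that the torus action can be replaced by a birational condition. Call a variety \emph{rationally connected} if its resolutions are; every unirational variety is an example. If such a normal projective $X$ has Picard number one, then $\Pic(X)$ is generated by an ample class $H$. Our main result is the following.

\begin{introthm}
Fix $d,\mu\in\ZZ_{>0}$ and $a\in\ZZ$. Consider the $d$-dimensional rationally connected normal projective varieties $X$ of Picard number one such that
\begin{enumerate}
\item $\mu D$ is Cartier for every Weil divisor $D$ on $X$,
\item $aH-K_X$ is nef, where $H$ is the ample generator of $\Pic(X)$.
\end{enumerate}
Then the polarized varieties $(X,H)$ form a bounded family.
\end{introthm}

\begin{introcor}
The rationally connected Fano varieties of Picard number one with given dimension and Picard index form a bounded family.
\end{introcor}

This contains the finiteness statements of~\cite{HHS,He}, though not their explicit bounds: our method is not effective. The Theorem also covers varieties with trivial or ample canonical class, and it gives a finiteness result for graded factorial rings, see Corollary~\ref{cor:ufd}. The Corollary above fails without rational connectedness, it fails in Picard number two, and it fails if the Picard index is replaced by the Gorenstein index, see Examples~\ref{ex:k3} to~\ref{ex:rank2}.

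For a locally factorial rational surface, $H$ splits off the unimodular Picard lattice of a resolution, which forces $H^2=1$. In higher dimensions we use instead the degree map $\Cl(X)\to\ZZ$, viewed as an integer valued \emph{weight function} on the divisors of a resolution. Unlike the condition of Picard number one, such a function is inherited by the bases in a tower of Mori fibre spaces. We show that the tower is birationally bounded unless a pseudoeffective threshold tends to zero. In that event, integrality produces a nonzero limit of moving classes that has weight zero, and this is impossible. The outcome is Theorem~\ref{thm:weights}, a volume bound valid for any Picard number.

The use of towers of Mori fibre spaces follows~\cite{BDS,Bi3}, and we rely throughout on Birkar's theorems~\cite{Bi1,Bi2,Bi3,Bi4}. Section~\ref{sec:weights} introduces weight functions. Section~\ref{sec:fib} treats Fano fibrations whose base is only birationally bounded; compare~\cite{Ji,Bi2} for a bounded base. Section~\ref{sec:contr} serves to pass from a bounded resolution to the singular variety. The main results and the examples are in Section~\ref{sec:bounds}.

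\section{Weight functions}\label{sec:weights}

Pairs have rational coefficients. We write $A_Z(Q)$ and $A_{Z,\Delta}(Q)$ for the log discrepancies of a prime divisor $Q$ over $Z$. We call $Q$ \emph{exceptional over $Z$} if its centre on $Z$ has codimension at least two. A \emph{model} of $Y$ is a projective variety $Z$ with a birational map to $Y$, and $D_Z$ denotes the strict transform of a divisor $D$ on $Y$.

We argue with sequences. All objects depend on an index $j$, which is mostly suppressed, and we pass to subsequences without mention. A sequence of projective schemes, sheaves, maps or graded algebras is \emph{bounded} if its members are fibres of one family of finite type. Degrees on a bounded variety refer to a relatively very ample divisor $L$ of the family. Subvarieties of bounded degree, ideals generated in bounded degree and maps given by linear systems of bounded degree are bounded.

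We may assume that the base of the family is irreducible and that each proper closed subset contains the parameters of only finitely many members. Then constructions on the geometric generic fibre spread out after a finite base change. In particular, normalizations, graphs and log resolutions of bounded objects can be taken bounded.

Let $Z$ be bounded, smooth and rationally connected. Then we may identify the groups $\Pic(Z)$ with a fixed lattice of line bundles on the total space. The pseudoeffective classes of bounded degree stay in a compact subset of $\Pic(Z)_\RR$. If $\Theta\ge0$ is a $\QQ$-divisor of bounded degree, then its multiplier ideal $\cJ(\Theta)$ is bounded, by Nadel vanishing and Castelnuovo--Mumford regularity. Moreover, see~\cite[Ch.~9]{La}, we have
\begin{equation}\label{eq:mult}
\ord_Q\Theta-A_Z(Q)\ <\ \ord_Q\cJ(\Theta)\ \le\ \ord_Q\Theta\ \le\ \deg(\Theta)\,A_Z(Q).
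\end{equation}

\begin{definition}
Let $Y$ be smooth, projective and rationally connected. A \emph{weight function} on $Y$ is a homomorphism $\gamma\colon\Pic(Y)\to\ZZ$ such that, for every $c\in\ZZ$, the supremum of $h^0(Y,D)$ over all $D$ with $\gamma(D)\le c$ is finite. A prime divisor $Q\subseteq Y$ is \emph{heavy} if $\gamma(Q)>0$.
\end{definition}

For a sequence of weight functions, the suprema may depend on $j$. We extend $\gamma$ linearly to $\Pic(Y)_\RR$. It is nonnegative on pseudoeffective classes: if $D$ were effective with $\gamma(D)<0$, then $kL+lD$ would have negative weight for $l\gg k$, and arbitrarily many sections.

For a dominant rational map $Y\dashrightarrow Z$ to a smooth projective variety, pulling back divisors gives a weight function on $Z$, namely
$$
\gamma_Z(D)\ :=\ \sum_{Q\subseteq Y}\gamma(Q)\ord_Q(D).
$$
If $Z$ is a model of $Y$, its \emph{defect} is the nonnegative integer
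$$
\df(Z)\ :=\ \gamma(K_Y)-\gamma_Z(K_Z)\ =\ \sum_{Q\subseteq Y}\gamma(Q)\,(A_Z(Q)-1).
$$
Thus the heavy divisors that are exceptional over $Z$ have total weight at most $\df(Z)$, and every heavy divisor satisfies $A_Z(Q)\le\df(Z)+1$.

\begin{definition}
Let $Z$ be bounded, smooth and rationally connected, with weight functions $\gamma$. A bounded sequence in $\Pic(Z)_\RR$ is \emph{tame} if it lies in the convex cone generated by finitely many fixed classes $e_i\in\Pic(Z)$ whose weights $\gamma(e_i)$ are bounded from below.
\end{definition}

Sums and bounded nonnegative multiples of tame sequences are tame. So are pull-backs under bounded morphisms compatible with the weight functions. We call a sequence of effective $\QQ$-divisors \emph{diffuse} if their largest coefficient tends to zero. The next lemma is the key use of integrality.

\begin{lemma}\label{lem:limit}
In this setting, let $\Theta$ be diffuse with tame class and $\gamma(\Theta)\to0$. Then the class of $\Theta$ tends to zero.
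\end{lemma}

\begin{proof}
We display the index $j$. By Carath\'eodory's theorem, $[\Theta_j]=\sum c_{ij}e_i$ with bounded $c_{ij}\ge0$. We may assume that $c_{ij}\to c_i$, and that each sequence of integers $\gamma_j(e_i)$ is constant or tends to $+\infty$. In the second case $c_i=0$, because $\gamma_j(\Theta_j)$ is bounded. Thus, for the limit $x:=\sum c_ie_i$, the weight $\gamma_j(x)$ does not depend on $j$, and
$$
\gamma_j(x)\ \le\ \lim\gamma_j(\Theta_j)\ =\ 0.
$$

Assume $x\ne0$, so that $\deg x>0$. Set $d:=\dim Z$. For $\lambda\in\ZZ_{>0}$ choose $N_\lambda\in\Pic(Z)$ such that $N_\lambda-\lambda x$ stays in a fixed compact set and $N_\lambda-\lambda x-K_Z-(d-1)L$ is relatively ample. Fix $\lambda$ and let $j$ be large. Then $N_\lambda-\lambda\Theta_j-K_Z-(d-1)L$ is ample, and $\cJ:=\cJ(\lambda\Theta_j)$ is trivial in codimension one.

A general intersection $C$ of $d-1$ members of $|L|$ misses the zero set of $\cJ$. By Nadel vanishing and the Koszul complex, $H^0(Z_j,\cJ(N_\lambda))\to H^0(C,N_\lambda)$ is onto. Hence
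$$
h^0(Z_j,N_\lambda)\ \ge\ \lambda\deg x-c
$$
with $c$ independent of $\lambda$ and $j$. By semicontinuity, this holds on all fibres of the family, and so for all $j$ and all $\lambda$. But for fixed $j$, the weights $\gamma_j(N_\lambda)$ are bounded from above. This contradicts the definition of a weight function.
\end{proof}

\begin{lemma}\label{lem:defect}
Let $Z$ be a bounded smooth model of $Y$ with bounded defect. After replacing $Z$ by a bounded smooth modification, we have $\ord_Q\Theta\to0$ for all diffuse $\Theta$ of bounded degree on $Z$ and all heavy $Q$ that are exceptional over $Z$.
\end{lemma}

\begin{proof}
Among all subsequences and bounded smooth modifications with constant defect, choose one with the smallest defect. Suppose that $\ord_Q\Theta$ stays away from zero along a subsequence. Since $A_Z(Q)$ is bounded, \eqref{eq:mult} gives a fixed $\lambda$ such that $\cJ(\lambda\Theta)$ vanishes on the centre of $Q$. This ideal is bounded, and it is trivial in codimension one for large $j$. On a bounded log resolution $Z'\to Z$ of it, the centre of $Q$ lies in the exceptional divisor. Thus $A_{Z'}(Q)<A_Z(Q)$, and so $\df(Z')<\df(Z)$, a contradiction.
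\end{proof}

\section{Fano fibrations over a birationally bounded base}\label{sec:fib}

We first recall the results that we need. Let $\pi\colon V\to B$ be a contraction and $(V,\Xi)$ a klt pair with $K_V+\Xi\sim_\QQ\pi^*D$. The canonical bundle formula reads
$$
D\ \sim_\QQ\ K_B+\Delta_B+M_B,
$$
with the discriminant $\Delta_B\ge0$ and the moduli part $M_B$. Both are also defined on birational modifications of $\pi$, and the moduli part does not change if a pull-back from the base is added to $\Xi$. If $B$ is projective, the moduli part descends to a sufficiently high model of $B$. There it is the pull-back of a nef and big divisor~\cite[Thm.~3.3]{Am}.

\begin{theorem}[Birkar]\label{thm:birkar}
Fix $d$ and $\eps>0$. In the above situation, let $(V,\Xi)$ be $\eps$-lc of dimension at most $d$, with $-K_V$ being $\QQ$-Cartier and big over $B$.
\begin{enumerate}
\item The coefficients of $\Delta_B$ are at most $1-\delta$, where $\delta>0$ depends only on $d$ and $\eps$.
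\item Let $B$ be a point, or a smooth projective curve whose genus and $\deg D$ are bounded from above. Then $V\to B$ is bounded, and $(V,(1+\eta)\Xi)$ is $\eps/2$-lc for a uniform $\eta>0$.
\end{enumerate}
\end{theorem}

Part~(i) is~\cite[Thm.~1.1]{Bi3}. Part~(ii) is contained in~\cite[Thms.~1.2--1.4]{Bi2}; to bound the morphism, add half of a general fibre to $\Xi$.

\begin{construction}\label{constr:fib}
Let $Y$ be smooth, projective and rationally connected of dimension $d>0$. Let $(Y,\Delta)$ be $\eps$-lc with $K_Y+\Delta$ pseudoeffective. Denote by $s\in(0,1]$ the smallest number such that $K_Y+s\Delta$ is pseudoeffective.

For $s'<s$, the minimal model program~\cite{BCHM} takes $(Y,s'\Delta)$ to a Mori fibre space $(Y',s'\Delta')\to B'$. We have $K_{Y'}+s''\Delta'\sim_\QQ0$ over $B'$ for some $s''\in(s',s]$. The general fibres are $\eps$-lc Fano varieties, hence bounded~\cite{Bi1}. Intersecting with a curve of bounded degree in the smooth locus of such a fibre, we see that $s''$ takes only finitely many values above $s/2$. We may thus choose $s'$ with $s''=s$. In particular, $s$ is rational.

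Let $(F,\Xi_F)$ be the generic fibre of $(Y',s\Delta')\to B'$. On a common resolution over the generic point of $B'$, the pull-back of $K_Y+s\Delta$ minus that of $K_F+\Xi_F$ is pseudoeffective and exceptional over $F$, hence effective. So the log discrepancies of $(F,\Xi_F)$ are at least those of $(Y,s\Delta)$, and $(F,\Xi_F)$ is $\eps$-lc.

Let $\pi\colon W\to B$ be a birational modification of $Y'\to B'$, with $W$ and $B$ smooth and projective and $W$ dominating $Y$. We define divisors $\Gamma$, $\Xi$ and $E$ on $W$.
\begin{itemize}
\item The coefficient of $\Gamma$ is $1-\eps/2$ along the divisors exceptional over $Y$ and along the horizontal divisors exceptional over $F$. Along all other divisors, it is that of $s\Delta$.
\item The divisor $\Xi$ is the crepant pull-back of $s\Delta'$ plus a pull-back from $B$. The latter is fixed by the following condition on $E:=\Gamma-\Xi$: for each prime divisor $w\subseteq B$, the smallest coefficient of $E$ along a divisor mapping onto $w$ is zero.
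\end{itemize}
Then $K_W+\Xi\sim_\QQ\pi^*D$ with $D=K_B+\Delta_B+M_B$.

We call $\pi$ a \emph{presentation} if $B$ is high enough for the moduli part, as above, and there is a reduced divisor $T\subseteq B$ with the following properties. The support of $\Gamma+\pi^*T$ has simple normal crossings. Over $B\setminus T$, the map $\pi$ is smooth, $\Gamma$ has relative simple normal crossings, and $\Xi$ has no vertical components. Presentations exist by resolution of singularities.
\end{construction}

\begin{lemma}\label{lem:mmp}
For a presentation, $D$ is pseudoeffective, and $\Delta_B$ is supported in $T$ with coefficients in $[0,1-\delta]$. Here $\delta>0$ depends only on $d$ and $\eps$.
\end{lemma}

\begin{proof}
The divisor $\Gamma$ is big over $B$, and $K_W+\Gamma\sim_\QQ E$ holds over $B$. By~\cite{BCHM}, the $\eps/2$-lc pair $(W,\Gamma)$ has a good minimal model over $B$. The horizontal part of $E$ is effective and exceptional over $F$, so it is contracted. Over the generic point of a prime divisor of $B$, the transform of $E$ is then effective, relatively nef, and misses a component of the fibre. Hence it vanishes there.

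Thus, outside a subset of codimension two in $B$, precisely the components of $E$ are contracted, and the minimal model is crepant to $(W,\Xi)$. Now Theorem~\ref{thm:birkar}(i) gives the bound on $\Delta_B$, and $\Delta_B$ vanishes outside $T$ by smoothness. Finally, $K_W+\Gamma$ dominates the pull-back of $K_Y+s\Delta$ and so is pseudoeffective. On the minimal model, it is the pull-back of a divisor on a birational modification of $B$, and this divisor pushes forward to $D$.
\end{proof}

\begin{proposition}\label{prop:fib}
Consider a sequence of presentations with $d$ and $\eps$ fixed. Let $\beta\colon B\to S$ be a birational morphism onto a bounded smooth variety, with exceptional locus contained in $T$. Suppose that $\beta_*(\Delta_B+M_B)$ has bounded degree. Then there is a bounded smooth model $Z$ of $W$, with a bounded morphism $\rho\colon Z\to S$ inducing the given fibration, such that the following holds.
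\begin{enumerate}
\item Let $\Sigma_Z$ be the sum of the prime divisors of $Z$ that are exceptional over $W$ or components of $E$. Then $\Gamma_Z+\Sigma_Z$ has bounded degree.
\item Let $Q\subseteq W$ be a prime divisor with $\ord_QE$ bounded. Suppose that $Q$ is horizontal, or maps onto a prime divisor $w\subseteq B$ with $A_S(w)$ bounded. Then $A_Z(Q)$ is bounded.
\end{enumerate}
\end{proposition}

The proof reduces to fibrations over curves. As $w$ need not be bounded, we have to choose the curves with some care.

\begin{lemma}\label{lem:curves}
Let $\beta\colon B\to S$ be as above. Let $T'\supseteq T$ be a reduced divisor and $w\subseteq T'$ a component with $A_S(w)$ bounded. Let $B^0\subseteq B$ be open with complement of codimension at least two. Then there is a smooth projective curve $C$ of bounded genus and a morphism $C\to B^0$ with the following properties:
\begin{enumerate}
\item the pull-back of $L$ from $S$ has bounded degree on $C$,
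\item $C$ is transversal to $T'$ and meets $w$,
\item at most one point of $C$ maps to the exceptional locus of $\beta$, and if there is one, it maps to $w$.
\end{enumerate}
The bounds do not depend on $T'$ and $B^0$.
\end{lemma}

\begin{proof}
If $w$ is not exceptional over $S$, take a general complete intersection curve on $S$. Otherwise set $e:=A_S(w)-1\ge1$, and choose an arc $\alpha(t)$ on $B$ transversal to $w$ at a general point. The Jacobian of $\beta$ vanishes to order $e$ along $\alpha$. By Hensel's lemma, every arc congruent to $\beta\circ\alpha$ modulo $t^{2e+1}$ lifts to an arc congruent to $\alpha$ modulo $t^{e+1}$, compare~\cite[Lemma~3.4]{DL}.

The graph of $\beta\circ\alpha$ modulo $t^{2e+1}$ is a curvilinear subscheme $\xi\subseteq S\times\PP^1$ of bounded length. Let $C$ be a general complete intersection curve containing $\xi$, cut out by hypersurfaces of degree $2e+2$. Then $C$ is smooth and connected, of bounded degree and genus. At $\xi$, its lift to $B$ agrees with $\alpha$ to first order. Away from $\xi$, the linear system is very ample. So there $C$ avoids any given subset of codimension two and is transversal to any given divisor. This gives the claims.
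\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fib}]
Set $k:=\dim F$, $f:=\beta\circ\pi$ and $P:=S\times\PP^k$. We assume first that $B$ is not a point.

\smallskip\noindent\emph{Step 1: a generically finite map $\varphi\colon W\dashrightarrow P$.}
By Theorem~\ref{thm:birkar}(ii), there are fixed integers $l\ge 1$ and $u\ge2/\eps$ such that $-lK_F$ is very ample and $(F,(1+\eta)\Xi_F)$ is $\eps/2$-lc for $\eta:=1/u$. Set $t:=lu$. Write $D=\beta^*D_S+G$ with $G$ exceptional over $S$. The class of $D_S$ is bounded.

We define a boundary $\Gamma'$ on $W$ such that
$$
\Lambda\ :=\ -lK_W+t\bigl(\Gamma'-(1+\eta)\Xi+(1+\eta)\pi^*G\bigr)
$$
is an integral divisor. Along the components of $E$ and the divisors lying over the exceptional locus of $\beta$, we take the unique coefficient in $[1-1/t,1)$ that achieves this. Along all other divisors, we set $\Gamma':=(1+\eta)\Xi=(1+\eta)\Gamma$. Then $(W,\Gamma')$ is log smooth and klt. Since $t(K_W+(1+\eta)\Xi)\sim_\QQ-lK_W+(t+l)\pi^*D$, we obtain
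\begin{equation}\label{eq:Lambda}
\Lambda\ \sim_\QQ\ t(K_W+\Gamma')-(t+l)f^*D_S.
\end{equation}

Popa and Schnell~\cite[Variant~1.6]{PS} proved the following. If $(W,\Gamma')$ is log canonical and a line bundle is $\QQ$-linearly equivalent to $t(K_W+\Gamma')$ plus the pull-back of an ample divisor on $S$, then its direct image twisted by $t(\dim S+1)L$ is globally generated. Hence $f_*\mathcal{O}_W(\Lambda+cf^*L)$ is globally generated for a bounded $c$.

On the generic fibre, $\Gamma'$ dominates the crepant pull-back of $(1+\eta)\Xi_F$. So there $\Lambda$ is the pull-back of $-lK_F$ plus an effective divisor. Consequently, $k+1$ general sections of $\Lambda+cf^*L$ define a generically finite map $\varphi\colon W\dashrightarrow P$ over $S$.

\smallskip\noindent\emph{Step 2: restriction to curves.}
Take $T'\supseteq T$ such that the fibres of $\pi$ outside $T'$ are general with respect to $F$, $\Gamma$ and $\varphi$. By generic smoothness, there is $B^0\subseteq B$ with complement of codimension at least two over which the following holds: $T'$ is smooth, each stratum of $\Gamma+\pi^*T'$ lying over $T'$ is smooth over $T'$, and $\varphi$ is defined at the generic points of all fibres.

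Let $C\to B^0$ be as in Lemma~\ref{lem:curves}, or a general complete intersection curve of $S$. Then $W_C:=W\times_BC$ is log smooth with respect to the restricted divisors, and $K_{W/B}$ restricts to $K_{W_C/C}$. Run the minimal model program for the restriction of $\Gamma$ over $C$. As in Lemma~\ref{lem:mmp}, it contracts precisely the components of $E|_{W_C}$. The result is an $\eps/2$-lc pair $(V,\Xi_V)$, crepant to $(W_C,\Xi|_{W_C})$, with $-K_V$ big over $C$. Moreover, $K_V+\Xi_V$ is the pull-back of $K_C+(\Delta_B+M_B)|_C$.

Since $M_B$ is nef, we have $M_B\le\beta^*\beta_*M_B$. As the coefficients of $\Delta_B$ lie in $[0,1]$, it follows that
$$
(\Delta_B+M_B)\cdot C\ \le\ \beta^*\beta_*(\Delta_B+M_B)\cdot C+1.
$$
The right hand side is bounded. By Theorem~\ref{thm:birkar}(ii), the fibration $V\to C$ is bounded, and so $\Xi_V$ has bounded degree.

The transform of $\Gamma'$ on $V$ is at most $(1+\eta)\Xi_V$ plus one fibre. Also $K_B\cdot C$ is bounded, because $A_S(w)$ is. Thus~\eqref{eq:Lambda} shows that $\varphi_C\colon V\dashrightarrow C\times\PP^k$ is given by a linear system of bounded degree. Hence $\varphi_C$ is bounded.

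\smallskip\noindent\emph{Step 3: the model $Z$.}
Let $\nu\colon Z_0\to P$ be the normalization of $P$ in $\CC(W)$, and define $\Sigma_{Z_0}$ as in~(i). Over a general complete intersection curve $C\subseteq S$, the variety $Z_0$ restricts to the normalization of $C\times\PP^k$ in $\CC(V)$. The components of $\Sigma_{Z_0}$ restrict to divisors that are exceptional over $V$. The remaining part of $\Gamma_{Z_0}$ restricts to the transform of $\Xi_V$.

By Step~2, the degree of $\nu$ is therefore bounded, and the branch divisor and $\nu_*(\Gamma_{Z_0}+\Sigma_{Z_0})$ have bounded bidegree on $C\times\PP^k$. As $\Pic(P)=\Pic(S)\times\ZZ$, these two effective divisors have bounded degree on $P$.

Finite normal covers of bounded degree with bounded branch divisor are bounded. Indeed, after shrinking the base of the family, the complements of the branch divisors have the same finitely generated fundamental group, and each of the finitely many covers in question spreads out. A bounded resolution $Z\to Z_0$ now satisfies~(i).

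\smallskip\noindent\emph{Step 4: discrepancies.}
Let $Q$ be as in~(ii). Choose $C$ as in Step~2, meeting $w$ if $Q$ is vertical, and such that $\varphi$ is defined at the generic point of a component $Q_C$ of $Q|_{W_C}$. We have $A_{V,\Xi_V}(Q_C)\le1+\ord_QE$. By the last assertion of Theorem~\ref{thm:birkar}(ii), the number $\ord_{Q_C}\Xi_V$ is bounded, and hence so is $A_V(Q_C)$.

Let $\widetilde V\to V$ be a bounded log resolution on which $\varphi_C$ is a morphism. Since $V$ is $\eps/2$-lc, we have $A_{\widetilde V}(Q_C)\le2A_V(Q_C)/\eps$. Applying~\eqref{eq:mult} to the ramification divisor on $\widetilde V$, we see that the order $r$ of the Jacobian of $W_C\dashrightarrow C\times\PP^k$ along $Q_C$ is bounded.

The Jacobian of $W\dashrightarrow B\times\PP^k$ has order at most $r$ along $Q$. For vertical $Q$, we also have $\ord_Q\pi^*w\le r+1$. So the Jacobian of $\varphi$ has order at most $r+(r+1)(A_S(w)-1)$ along $Q$, where the second term is absent for horizontal $Q$. Since $\varphi$ factors through the morphism $Z\to P$, this order is at least $A_Z(Q)-1$. This proves~(ii).

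\smallskip
If $B$ is a point, take for $Z$ a bounded log resolution of $F$. Then~(i) is clear, and~(ii) is the first half of Step~4 with $V=F$.
\end{proof}

\section{Contractions of bounded varieties}\label{sec:contr}

To bound a polarized variety by its numerical data, one usually invokes a theorem of Matsusaka type, such as~\cite{Ko} for surfaces or~\cite{Ma} for rational singularities. We will have a bounded resolution at hand and use the following statement instead. The reductions in its proof are modelled on those of Keel~\cite{Ke}.

\begin{proposition}\label{prop:semiample}
Let $(V,\cL)$ be a bounded sequence of projective schemes with line bundles. Suppose that each $\cL$ is the pull-back of an ample line bundle $H$ under a morphism $g\colon V\to X$ to some projective scheme. Then a bounded power of $\cL$ is globally generated.
\end{proposition}

Set $R_X:=\bigoplus_{k\ge0}H^0(X,kH)$; this sequence is not assumed to be bounded. In this section, an \emph{algebra} or \emph{module} is a bounded sequence of graded algebras or modules whose members are finite over $R_X$. Maps between them are bounded, $R_X$-linear and of degree zero.

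We call a kernel or equalizer $R_1\subseteq R$ \emph{large} if $R$ is finite over $R_1$ on the geometric generic fibre. Equivalently, the elements of positive degree of $R_1$ have no common zero on $\Proj R$ there. In that case $R_1$ is finitely generated, and its formation commutes with specialization by generic flatness. So $R_1$ is again an algebra in our sense.

We use the following observation. Let the algebra $R$ be a domain. Its rank over the image of $R_X$ is at most its multiplicity, because every subvariety of $X$ has $H$-degree at least one. Hence:
\begin{itemize}
\item[$(*)$] The coefficients of the characteristic polynomials of homogeneous generators of $R$ have bounded degree. They lie in the normalization of the image of $R_X$, and $R$ is integral over them.
\end{itemize}

\begin{lemma}\label{lem:large}
The kernel of a derivation $\partial\colon R\to M$ into a module is large. So is the equalizer of two homomorphisms of algebras $R\to R'$.
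\end{lemma}

\begin{proof}
We may always replace $R$ by a large subalgebra. For the first claim we use induction on $\dim M$. Filtering $M$ and treating the quotients one after the other, we may assume that $M$ is a module over a domain $R/\mathfrak p$ of dimension at most $\dim M$. Then $\partial(\mathfrak p)$ is a submodule, and $\partial$ induces a derivation $\bar\partial\colon R/\mathfrak p\to M/\partial(\mathfrak p)$.

For each $j$, this derivation kills the image of $R_X$, over which $R/\mathfrak p$ is finite. As the characteristic is zero, $\bar\partial$ takes values in the torsion submodule, which has smaller dimension. So $\ker\bar\partial$ is large. Its elements lift to $\ker\partial$, and $\ker\partial$ contains $\mathfrak p^2$. Hence $\ker\partial$ is large.

For the second claim we use induction on $\dim R'$, the Artinian case being clear. If the two maps agree modulo an ideal $I$, their difference is a derivation into $I/I^2$. By the first claim, we may thus assume that $R'$ is reduced. Passing to the factors of the normalization, we may assume that $R'$ is a normal domain. Replace $R$ by its image in $R'\times R'$. The equalizer is then the intersection of $R$ with the diagonal.

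Let $R^\nu\subseteq R'\times R'$ be the normalization of $R$, and $R_1$ its intersection with the diagonal. Then $R_1$ contains the normalization of the image of $R_X$. By~$(*)$, applied to the factors of $R^\nu$, it is large in $R^\nu$. Let $\mathfrak c$ be the conductor of $R\subseteq R^\nu$. By induction, the equalizer of the two projections $R_1\times R\to R^\nu/\mathfrak c$ is large. Its image in $R_1$ is $R_1\cap R$. So $R_1\cap R$ is large in $R_1$, and hence in $R$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:semiample}]
We show by induction on $\dim V$ that $\cL$ is semiample on the geometric generic fibre. Write $R(V)$ for the section ring of $\cL$. Once the claim is known for $V$, this is an algebra in our sense, and $\bigoplus_{k\ge0}H^1(V,\mathcal N\otimes\cL^k)$ is a module for every bounded coherent sheaf $\mathcal N$.

First let $V$ be normal and irreducible. If $g$ is not generically finite, then a component $V'$ of a general hyperplane section maps onto $g(V)$. By induction, $(*)$ applies to $R(V')$. The resulting elements lie in the normal ring $R(V)$, have bounded degree, and have no common zero on $V$.

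If $g$ is generically finite, then $\cL$ is nef and big on the geometric generic fibre. There, write $\cL^q=\mathcal A(G)$ with $\mathcal A$ ample and $G$ an effective Cartier divisor. By Fujita's vanishing theorem, there is $b>0$ such that $H^1(V,\cL^k(-bG))=0$ for all $k\ge bq$. By induction, $\cL$ is semiample on the scheme $bG$. Its sections lift, and so $\cL$ is semiample on $V$.

Next let $V$ be reduced, with normalization $V^\nu$ and conductor subschemes $U\subseteq V$ and $U^\nu\subseteq V^\nu$. The claim holds for $V^\nu$, $U$ and $U^\nu$. The ring $R(V)$ is the equalizer of the two maps $R(V^\nu)\times R(U)\to R(U^\nu)$, so Lemma~\ref{lem:large} gives the claim for $V$.

Finally, let $V'\subseteq V$ be defined by an ideal $\mathcal N$ of square zero, and suppose that the claim holds for $V'$. The sections that lift to $V$ form the kernel of the connecting map $R(V')\to\bigoplus H^1(V',\mathcal N\otimes\cL^k)$. This map is a derivation, so Lemma~\ref{lem:large} applies again.
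\end{proof}

\section{Bounds for rationally connected varieties}\label{sec:bounds}

Let $X$ be normal, projective and rationally connected. Then $\Pic(X)$ embeds into the Picard lattice of a resolution, and $\Cl(X)$ is a quotient of this lattice. If $X$ has Picard number one, then $\Pic(X)$ therefore has an ample generator.

\begin{theorem}\label{thm:main}
Fix $d,\mu\in\ZZ_{>0}$ and $a\in\ZZ$. Consider the $d$-dimensional rationally connected normal projective varieties $X$ of Picard number one such that
\begin{enumerate}
\item $\mu D$ is Cartier for every Weil divisor $D$ on $X$,
\item $aH-K_X$ is nef, where $H$ is the ample generator of $\Pic(X)$.
\end{enumerate}
Then the polarized varieties $(X,H)$ form a bounded family.
\end{theorem}

Taking $a=0$ gives the first of the following consequences.

\begin{corollary}\label{cor:fano}
The rationally connected Fano varieties of Picard number one with given dimension and Picard index form a bounded family.
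\end{corollary}

\begin{corollary}\label{cor:ufd}
Fix $n\ge2$ and $a\in\ZZ$. The standard graded factorial $\CC$-algebras of dimension $n$ with unirational field of fractions and $a$-invariant at most $a$ lie in finitely many families. In particular, their multiplicity, their number of generators and the degrees of their relations are bounded in terms of $n$ and $a$.
\end{corollary}

\begin{proof}
For such an algebra $R$, the variety $X=\Proj R$ is unirational with $\Cl(X)=\Pic(X)=\ZZ H$. We have $K_X\sim a(R)H$, and $R$ is the section ring of $H$. So Theorem~\ref{thm:main} applies with $\mu=1$.
\end{proof}

The following result is the core of the proof. It has no assumption on the Picard number, which is what allows an induction on the dimension.

\begin{theorem}\label{thm:weights}
Fix $d$, $a$ and $\eps>0$. Consider a sequence of $\eps$-lc pairs $(Y,\Delta)$, where $Y$ is smooth, projective and rationally connected of dimension $d$ and carries a weight function $\gamma$. Suppose that $K_Y+\Delta$ is pseudoeffective and $\gamma(K_Y+\Delta)\le a$. Then, after passing to a subsequence, there is a bounded smooth model $Z$ of $Y$ such that
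\begin{enumerate}
\item $\Delta_Z+\Sigma$ has bounded degree, where $\Sigma$ is the sum of the prime divisors of $Z$ that are exceptional over $Y$,
\item the defect of $Z$ is bounded,
\item the class of $K_Z+\Delta_Z$ is tame.
\end{enumerate}
In particular, $\vol(K_Y+\Delta)$ is bounded in terms of $d$, $a$ and $\eps$.
\end{theorem}

\begin{proof}
The last claim follows from~(i), since $\vol(K_Y+\Delta)\le\vol(K_Z+\Delta_Z+\Sigma)$. We use induction on $d$, the case $d=0$ being trivial. Let $s$ be the threshold of Construction~\ref{constr:fib}.

\smallskip\noindent\emph{Step 1: a bounded model over which the heavy divisors have bounded discrepancy.}
Choose a presentation $\pi_0\colon W_0\to B_0$ such that $T$ has simple normal crossings and every prime divisor of $Y$ is horizontal or maps onto a divisor of $B_0$. For this, one has to extract finitely many divisorial valuations of the base.

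Since $M_{B_0}$ is the pull-back of a nef and big divisor, it is $\QQ$-linearly equivalent to a semiample divisor plus an arbitrarily small multiple of a fixed effective one. By Lemma~\ref{lem:mmp}, we thus find $0\le M\sim_\QQ M_{B_0}$ such that $(B_0,\Delta_{B_0}+2M)$ is $\delta/2$-lc. Set $\Delta^\flat:=\Delta_{B_0}+M$. Then $K_{B_0}+\Delta^\flat$ is pseudoeffective.

For a prime divisor $Q\subseteq Y$, let $e_Q$ be the coefficient of $s\Delta-\Xi$ along $Q$. By construction, $0\le e_Q\le\ord_QE\le e_Q+1$. Pushing $K_{W_0}+\Xi\sim_\QQ\pi_0^*(K_{B_0}+\Delta^\flat)$ forward to $Y$ gives
\begin{equation}\label{eq:budget}
\gamma_{B_0}(K_{B_0}+\Delta^\flat)+\sum_{Q\subseteq Y}\gamma(Q)e_Q\ =\ \gamma(K_Y+s\Delta)\ \le\ a.
\end{equation}
All terms on the left are nonnegative. So the induction hypothesis applies to $(B_0,\Delta^\flat)$ and $\gamma_{B_0}$, and gives a bounded smooth model $S$ of $B_0$. By the choice of $B_0$, the weight functions induced on $S$ by $\gamma$ and by $\gamma_{B_0}$ agree.

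Take a second presentation $W\to B$ dominating the first and equal to it outside a subset of codimension two in $B_0$. We choose it such that $\beta\colon B\to S$ is a morphism with exceptional locus in $T$. We check that $\beta_*(\Delta_B+M_B)$ has bounded degree. Let $w$ run through the prime divisors of $S$ that are exceptional over $B_0$. Then $\sum w$ and $\Delta^\flat_S$ have bounded degree. The divisor
$$
K_S+\Delta^\flat_S+\sum\bigl(1-A_{B_0,\Delta^\flat}(w)\bigr)w
$$
is pseudoeffective, so $\sum A_{B_0,\Delta^\flat}(w)\,w$ has bounded degree. By the choice of $M$, we have $\ord_wM\le A_{B_0,\Delta^\flat}(w)$. Representing $M_B$ by the pull-back of $M$, we have $\beta_*(\Delta_B+M_B)\le\Delta^\flat_S+\sum(1+\ord_wM)\,w$, and the bound follows.

Proposition~\ref{prop:fib} now gives $\rho\colon Z\to S$. We have $s\Delta_Z\le\Gamma_Z$ and $\Sigma\le2\Gamma_Z+\Sigma_Z$, so both divisors have bounded degree. Let $Q\subseteq Y$ be heavy. Then $e_Q\le a$ by~\eqref{eq:budget}. If $Q$ maps onto a divisor $w\subseteq B_0$, then $\gamma_{B_0}(w)\ge\gamma(Q)>0$, and hence $A_S(w)\le\df(S)+1$. By Proposition~\ref{prop:fib}(ii), there is a constant $c$ with $A_Z(Q)\le c$ for all heavy $Q$. All these properties persist under bounded smooth modifications of $Z$.

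\smallskip\noindent\emph{Step 2: bounding the defect.}
Choose an effective ample $\QQ$-divisor $N$ on $Y$ so small that $\gamma(N)\le1$ and $\deg N_Z\le1$ hold and $(Y,s\Delta+N)$ is $\eps/2$-lc. Choose $0\le G\sim_\QQ K_Y+s\Delta+N$. Then $\gamma(G)\le a+1$.

The sub-pair $(Y,s\Delta+N-G)$ has trivial log canonical class. So it is crepant to a sub-pair $(Z,\Psi^+-\Psi^-)$, where $\Psi^\pm\ge0$ have no common components. Here $\Psi^+\le s\Delta_Z+N_Z+\Sigma$ has bounded degree. The log discrepancies
$$
b(v)\ :=\ A_Z(v)-v(\Psi^+)+v(\Psi^-)
$$
are at least $\eps/2$ for all positive integer multiples $v$ of divisorial valuations. For prime divisors $Q\subseteq Y$ we have $b(\ord_Q)\le1+\ord_QG$.

Set $\lambda:=4c/\eps$, assuming as we may that $\eps$ is rational. Let $Z'\to Z$ be a bounded log resolution of $\cJ:=\cJ(\lambda\Psi^+)$. Its exceptional locus and the zero set of $\cJ$ form a simple normal crossing divisor. Let $Q$ be heavy and exceptional over $Z'$, and set $v:=\ord_Q$. Let $v'$ be the monomial valuation on $Z'$ that has the same values as $v$ on the components of this divisor, centred on the stratum containing the centre of $v$. By~\cite[Lemma~4.7, Cor.~5.4]{JM}, we have $v'\le v$ on ideals, $v'(\cJ)=v(\cJ)$, and $A_Z(v')<A_Z(v)$ unless $v=v'$. From~\eqref{eq:mult} we get
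$$
v(\Psi^+)\ \le\ \frac{v(\cJ)+c}{\lambda}\ =\ \frac{v'(\cJ)}{\lambda}+\frac\eps4\ \le\ v'(\Psi^+)+\frac\eps4.
$$

Suppose $v\ne v'$. If $v'$ is trivial, then $b(v)\ge A_Z(v)-\eps/4\ge2-\eps/4$. Otherwise, as $A_Z(v)$ and $A_Z(v')$ are integers, we have
$$
b(v)\ \ge\ b(v')+1-\eps/4\ \ge\ 1+\eps/4.
$$
In both cases $\ord_QG\ge\eps/4$. So the total weight of these $Q$ is at most $4(a+1)/\eps$.

The divisors $Q$ with $v=v'$ are monomial with weights at most $c$. They all appear on one bounded smooth toroidal modification of $Z'$. Replacing $Z$ by it, we obtain $\df(Z)\le4c(a+1)/\eps$, which is~(ii). We modify $Z$ once more so that it satisfies Lemma~\ref{lem:defect}.

\smallskip\noindent\emph{Step 3: the classes $-K_Z$ and $K_Z+s\Delta_Z$ are tame.}
The first claim holds because $\gamma_Z(-K_Z)\ge-\gamma(K_Y)\ge-a$. For the second, define all canonical divisors by fixed rational forms of the function fields. Then $K_{W_0}+\Xi-\pi_0^*(K_{B_0}+\Delta^\flat)$ is a rational multiple of a principal divisor. Subtracting the same multiple on $Z$, we obtain
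$$
K_Z+s\Delta_Z\ \sim_\QQ\ \rho^*(K_S+\Delta^\flat_S)+R.
$$
The first summand is tame by induction, and so the class of $R$ is bounded.

Call a prime divisor $Q\subseteq Z$ \emph{ordinary} if it is a divisor of $Y$ and $\rho(Q)$ has codimension at most one. Along an ordinary $Q$, the coefficient of $R$ is $e_Q\ge0$, and it vanishes unless $Q\subseteq\Sigma_Z$. The other prime divisors have bounded total degree, because $\Sigma$ and $\rho$ are bounded.

Let $Q$ be not ordinary. If it is a divisor of $Y$, then it maps onto a divisor $w\subseteq B_0$ that is exceptional over $S$, and thus $\gamma(Q)\le\gamma_{B_0}(w)\le\df(S)$. The other contributions to $\gamma_Z(Q)$ come from heavy divisors that are exceptional over $Z$. So~\eqref{eq:mult} gives, in any case,
$$
\gamma_Z(Q)\ \le\ \df(S)+2\deg(Q)\df(Z).
$$
Hence $R$ has boundedly many components, their classes may be assumed fixed, and those with negative coefficient have bounded weight. Therefore $R$ is tame, and so is $K_Z+s\Delta_Z$.

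\smallskip\noindent\emph{Step 4: the threshold $s$ does not tend to zero.}
Suppose that $s\to0$. From
$$
0\ \le\ \gamma(K_Y+s\Delta)\ \le\ (1-s)\gamma(K_Y)+sa
$$
we see that the integer $\gamma(K_Y)$ is nonnegative for large $j$. Hence $\gamma(\Delta)\le a$ and $\gamma(s\Delta)\to0$. The divisor $\Theta:=s\Delta_Z$ is diffuse, and it is tame by Step~3. Summing over the heavy $Q$ that are exceptional over $Z$, we obtain from Step~2 and Lemma~\ref{lem:defect} that
$$
0\ \le\ \gamma_Z(\Theta)\ \le\ \gamma(s\Delta)+\sum\gamma(Q)\ord_Q\Theta\ \longrightarrow\ 0.
$$
By Lemma~\ref{lem:limit}, the class of $\Theta$ tends to zero.

On the other hand, $(Y,s\Delta)$ is canonical for $s\le1/2$, because $Y$ is smooth and $(Y,\Delta)$ is klt. So $K_Z+\Theta$ is pseudoeffective. But the varieties $Z$ are covered by rational curves of one fixed class with negative canonical degree. This is a contradiction.

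Thus we may assume that $1/s$ is bounded. Then~(i) follows from Step~1, and~(iii) follows from Step~3 and the identity
\[
K_Z+\Delta_Z\ =\ \frac1s\,(K_Z+s\Delta_Z)+\Bigl(\frac1s-1\Bigr)(-K_Z).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to show that every sequence of such $(X,H)$ has a bounded subsequence. Let $f\colon Y\to X$ be a resolution. Define $\gamma\colon\Pic(Y)\to\ZZ$ by
$$
\mu f_*D\ \sim\ \gamma(D)H.
$$
We have $h^0(Y,D)\le h^0(X,f_*D)$. The group $\Cl(X)$ is finitely generated of rank one, so it has only finitely many effective classes below a given degree. Thus $\gamma$ is a weight function.

Choose a general $0\le\Delta\sim_\QQ(d+2)f^*H$ such that $(Y,\Delta)$ is $1/2$-lc. By Kawamata--Viehweg vanishing, $K_Y+kf^*H$ has a section for some $1\le k\le d+1$. So $K_Y+\Delta$ is big, and its weight is at most $\mu(a+d+2)$. By Theorem~\ref{thm:weights}, the numbers
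$$
H^d\ \le\ \vol\bigl(K_Y+(d+2)f^*H\bigr)
$$
are bounded.

Now we use Birkar's theorem on the descent of nef divisors~\cite[Thm.~1.2]{Bi4}, in the following form. If $Y$ is smooth and projective of fixed dimension and $M$ is a nef Cartier divisor such that $K_Y+M$ is big of bounded volume, then $M$ descends to a bounded smooth model $V$ of $Y$, on which it has bounded degree.

We apply this to $M=(d+2)f^*H$. Since $M$ descends to $V$, the map $g\colon V\dashrightarrow X$ is a morphism. The nef line bundle $g^*H$ has bounded degree, so $(V,g^*H)$ is bounded. By Proposition~\ref{prop:semiample}, a bounded power of $g^*H$ is globally generated. The Stein factorization of the resulting morphism is $g$. Hence $(X,H)$ is bounded.
\end{proof}

We close with three series of Fano varieties of unbounded anticanonical degree, which show that the assumptions of Corollary~\ref{cor:fano} are needed.

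\begin{example}\label{ex:k3}
Rational connectedness cannot be omitted. Take a K3 surface whose Picard group is generated by an ample class of degree $2g-2$, and let $X$ be the projective cone over it. Then $X$ is log canonical, $\Cl(X)=\Pic(X)=\ZZ\cdot K_X$ holds, and $(-K_X)^3=2g-2$. Note that $X$ is rationally chain connected.
\end{example}

\begin{example}
The Picard index cannot be replaced by the Gorenstein index. Consider the rational threefold
$$
X\ =\ V(T_1^3T_4+T_2^3T_5+T_3^{k+3})\ \subseteq\ \PP(1,1,1,k,k).
$$
By~\cite[Thm.~1.9, Props.~1.11 and~2.5]{HHS}, we have $\Cl(X)=\ZZ$, $\Pic(X)=k\ZZ$ and $-K_X=k$. So $X$ is a Gorenstein Fano variety, with $(-K_X)^3=k(k+3)$.
\end{example}

\begin{example}\label{ex:rank2}
The statement fails in Picard number two, even for locally factorial varieties with a torus action of complexity one. Grade $\CC[T_1,\ldots,T_5,S_1,S_2]$ by
\begin{gather*}
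\deg T_1=\deg T_3=(1,4k),\qquad\deg T_2=\deg T_4=(1,0),\\
\deg T_5=(1,k),\qquad\deg S_1=\deg S_2=(0,1).
\end{gather*}
In the associated $\PP^4$-bundle over $\PP^1$, let $X$ be the fourfold defined by
$$
T_1T_2^3+T_3T_4^3+T_5^4\ =\ 0.
$$
Then $X\to\PP^1$ is Zariski locally trivial, and its fibre is the locally factorial rational quartic no.~6 of~\cite[Thm.~3.2]{HHS}. So $X$ is rational with $\Cl(X)=\Pic(X)=\ZZ^2$. The class $N=(1,4k)$ is base point free and relatively ample. With the fibre class $F=(0,1)$, adjunction gives $-K_X=N+(k+2)F$. Hence $X$ is a Fano variety, and
$$
(-K_X)^4\ \ge\ 4(k+2)\,N^3\cdot F\ =\ 16(k+2).
$$
\end{example}

\end{document}
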